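\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathscr{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Critical extinction for the KPP equation with branching noise\\ via strong localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the stochastic PDE $\partial_tu=\frac16\partial_x^2u+\theta u-u^2+\sqrt{2u}\,\dot W$ on the real line, where $\dot W$ is space-time white noise. Mueller and Tribe showed in 1994 that compactly supported solutions die out when $\theta$ is below a critical value $\theta_c$, and can survive when $\theta$ is above it. We prove that they die out at $\theta=\theta_c$, so that the transition is continuous, and that the extinction time has exponential tails for every $\theta<\theta_c$. We also prove that the critical birth rate of the one-dimensional contact process of range $M=\lfloor n^{3/2}\rfloor$ is $1+(\theta_c+o(1))M^{-2/3}$. The main tool is a localization that is uniform in the range and remains accurate for exponentially long times.
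\end{abstract}

\section{Introduction}

This article determines what happens at the critical point of the stochastic PDE
\begin{equation}\label{KPP}
\partial_tu=\tfrac16\partial_x^2u+\theta u-u^2+\sqrt{2u}\,\dot W\quad\text{on }(0,\infty)\times\R,\qquad u(0)=f\ge0,
\end{equation}
where $\theta\ge0$ and $\dot W$ is space-time white noise. The equation describes a population that diffuses, branches, and competes locally. In physics it is the Langevin equation of directed percolation, or Reggeon field theory; see Mu\~noz \cite{Munoz}.

Let $\C$ be the space of continuous $f:\R\to\R_+$ for which all the norms $\sup_x\e^{-a|x|}f(x)$, $a>0$, are finite, with the topology of those norms. Let $\C_c$ consist of its compactly supported elements. For $f\in\C$, \eqref{KPP} has a solution that is unique in law. It is a Markov process on $\C$, it preserves $\C_c$, and $0$ is absorbing \cite{MT94,Tribe}. Write $\P_f$ for its law, and define the survival probability
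\[
\rho_\theta(f):=\P_f\{u(t)\neq0\text{ for all }t\ge0\}\qquad(f\in\C_c).
\]
Mueller and Tribe \cite{MT94} found a number $\theta_c\in(0,\infty)$ such that, for every nonzero $f\in\C_c$,
\begin{equation}\label{MT}
\rho_\theta(f)=0\ \text{ if }\theta<\theta_c,\qquad \rho_\theta(f)>0\ \text{ if }\theta>\theta_c.
\end{equation}
(They write the equation as $\partial_tv=\partial_x^2v+\vartheta v-v^2+\sqrt v\,\dot W$. A linear change of variables turns it into \eqref{KPP} with $\theta=24^{1/3}\vartheta$.)

The supercritical phase has since been studied in detail. Tribe \cite{Tribe} constructed travelling waves, Horridge and Tribe \cite{HT} studied the stationary distributions, and Kliem \cite{Kliem} proved that fronts have positive speed for every $\theta>\theta_c$. As far as we know, the case $\theta=\theta_c$, which \eqref{MT} omits, has remained open. Our main result settles it.

\begin{theorem}\label{th:crit}
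For every $f\in\C_c$ we have $\rho_{\theta_c}(f)=0$ and $\lim_{\theta\downarrow\theta_c}\rho_\theta(f)=0$. Moreover, when $\theta=\theta_c$,
\[
\lim_{t\to\infty}\ \sup_{f\in\C}\ \E_f\int_0^1u(t,x)\,\d x=0,
\]
and the point mass at $0$ is the only stationary distribution on $\C$.
\end{theorem}

The next theorem says that the transition is also sharp.

\begin{theorem}\label{th:sharp}
\begin{enumerate}
\item If $\theta<\theta_c$, then there are $c,C>0$ such that, for all $f\in\C_c$ and $t\ge1$,
\[
\P_f\{u(t)\ne0\}+\E_f\int_\R u(t,x)\,\d x\le C\e^{-ct}\int_\R f(x)\,\d x.
\]
\item There is $c>0$ such that $\rho_\theta(f)\ge c\,(\theta-\theta_c)$ whenever $\theta_c<\theta\le\theta_c+1$ and $f\in\C_c$ is at least $1$ on $[0,1]$.
\end{enumerate}
\end{theorem}

Our proofs also answer a question about particle systems. In the contact process of range $M$ on $\Z$, a particle dies at rate $1$, and at rate $\lambda$ it sends an offspring to one of the $2M$ nearest sites, chosen uniformly. Births onto occupied sites are suppressed. Let $\lambda_c(M)$ be the threshold for survival from finite sets. Bramson, Durrett, and Swindle \cite{BDS} proved that $\lambda_c(M)-1$ is of order $M^{-2/3}$, and Mueller and Tribe \cite{MT95} showed that \eqref{KPP} is the scaling limit in that window. Durrett and Perkins \cite{DP} found the sharp asymptotics of the critical value in dimensions $d\ge2$. In dimension one the constant has been conjectured to be $\theta_c$; see the introduction of \cite{DP}. The difficulty is that a scaling limit controls only bounded time intervals.

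\begin{theorem}\label{th:range}
If $M_n:=\lfloor n^{3/2}\rfloor$, then $\lim_{n\to\infty}M_n^{2/3}\,(\lambda_c(M_n)-1)=\theta_c$.
\end{theorem}

\begin{remark}
We restrict ourselves to the ranges $M_n$ in order to quote the invariance principle of \cite{MT95} as it is stated there. The rest of the proof uses only $M_n\sim n^{3/2}$, and so applies to every such sequence for which that principle holds. We obtain no rate of extinction at $\theta_c$.
\end{remark}

One step of our proof draws on the strong localization of Chen, Khoshnevisan, and Pu \cite{CKP}, which refines a construction of Conus et al.\ \cite{CJKS}. For an SPDE with Lipschitz coefficients, they cut off the heat kernel in the Picard iteration and obtain a field whose distant values are independent. The cut-off costs an error with Gaussian decay in its radius, and spatial ergodicity at each fixed time follows.

We use a similar cut-off over long times. Picard iteration is not available for \eqref{KPP}; for the equation without drift, even pathwise uniqueness has just been reported to fail \cite{nonuniq}. We therefore apply the cut-off to the approximating contact processes, with bounds that are uniform in the range. The cut-off must now be maintained for as long as the localized system lives. In one dimension that lifetime is at most exponential in the radius, so the Gaussian error is still negligible (Lemma \ref{lem:loc}). As a result we need to observe the system only at integer times, and survival becomes detectable in a bounded box (Theorem \ref{th:block}).

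For a contact process of \emph{fixed} range, critical extinction is the theorem of Bezuidenhout and Grimmett \cite{BG90}. We follow their choice of scales, their square-root argument, and their steering; see also Liggett \cite[Section I.2]{Liggett}. Their estimates degenerate as the range grows, however. A single particle almost never lives for a macroscopic time, and the fully occupied intervals that they use as seeds essentially never occur. We replace particle counts by a truncated mass, and seeds by a gluing lemma. The backward induction in which that lemma is used resembles an argument of Kozma and Nitzan \cite{KN}. For fixed range, sharpness is due to \cite{BG91,AJ}, and our proof of Theorem \ref{th:sharp} adapts the argument of Swart \cite{Swart}.

The paper is arranged as follows. In \S\ref{sec:CP} we introduce the contact processes and prove uniform upper bounds. In \S\ref{sec:IP} we relate their survival to that of $u$. Uniform lower bounds are proved in \S\ref{sec:conn}. The localization is carried out in \S\ref{sec:loc} and yields the finite-volume criterion of \S\ref{sec:block}. Section \ref{sec:sus} treats the subcritical side and ends with the proofs of the three theorems.

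Throughout, $0\le\theta\le\Theta:=\theta_c+2$, and $n$ is a large integer. We write $a\lesssim a'$ when $a\le Ca'$ for an absolute constant $C$. No constant depends on $n$. The cardinality of a set $A$ is $|A|$.

\section{Long-range contact processes}\label{sec:CP}

Let $\SS:=n^{-2}(\Z+\frac12)$, $M:=M_n$, and $b:=n+\theta$. We identify intervals with their traces on $\SS$. The \emph{cell} $I_j:=(j,j+1)$, $j\in\Z$, has $n^2$ sites. Let $Q(x,y):=1/(2M)$ if $0<|x-y|\le n^{-1/2}$, and $Q(x,y):=0$ otherwise.

The time line of each site $x$ carries independent Poisson \emph{marks}: deaths at rate $n$, and arrows to $y$ at rate $bQ(x,y)$. An \emph{open path} moves forward in time, may jump along arrows, and meets no death. Let $\xi_t^{A,J}$ be the set of sites reached at time $t$ by open paths that start in $A$ at time $0$ and stay in the interval $J$. We omit $J$ when $J=\R$. Up to a change of units, $\xi$ is the contact process of range $M$ with $\lambda=1+\theta/n$.

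We use three standard properties \cite{Liggett}. The first is additivity, $\xi_t^{A\cup A'}=\xi_t^A\cup\xi_t^{A'}$. The second is self-duality, $\P\{\xi_t^A\cap D\ne\varnothing\}=\P\{\xi_t^D\cap A\neq\varnothing\}$. The third is the FKG inequality for events that are increasing in the arrows and decreasing in the deaths; it remains valid if the initial set has a product law.

The size of a set will be measured by its \emph{weight},
\[
W(A):=\sum_{j\in\Z}w(A\cap I_j),\qquad\text{where}\quad w(A):=\min(|A|/n\,,1).
\]
The weight is increasing and subadditive, and $W(A)\le|A|/n$.

Let $X$ be the random walk that jumps at rate $b$ according to $Q$, and let $p_t$ be its transition kernel. For every measurable set $\Gamma$ of trajectories on $[0,t]$,
\begin{equation}\label{first}
\E\,\#\{\text{open paths from $(x,0)$ that belong to }\Gamma\}=\e^{\theta t}\,\P_x\{X\in\Gamma\}.
\end{equation}
Doob's inequality for the exponential martingale gives
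\begin{equation}\label{tail}
\P_x\Big\{\sup_{s\le t}|X_s-x|\ge r\Big\}\le2\e^{-\kappa r+2\kappa^2t}\qquad(0\le\kappa\le\sqrt n).
\end{equation}
Fourier inversion shows that $Q^k(x,y)\lesssim1/(M\sqrt k)$ for $k\ge1$. Averaging over the Poisson number of jumps, we obtain
\begin{equation}\label{sup}
(Qp_t)(x,y)\lesssim n^{-2}t^{-1/2}\quad(t>0),\qquad p_t(x,y)\lesssim n^{-2}\quad(\tfrac12\le t\le1).
\end{equation}
Fourier inversion also gives the local limit theorem: $n^2p_1(x,y)$ differs from the $N(0,\frac13)$ density at $x-y$ by $o(1)$, uniformly in $x$ and $y$.

\begin{lemma}\label{lem:upper}
There is an absolute constant $C_0$ such that, for all $x\in\SS$ and finite $A\subset\SS$:
\begin{enumerate}
\item $\P\{x\in\xi_t^{\SS}\}=\P\{\xi_t^{\{x\}}\ne\varnothing\}\le C_0/(nt)$ for $0<t\le1$;
\item $\E|\xi_t^A|\le C_0\,nW(A)$ for $\frac12\le t\le1$;
\item $\P\{\xi_1^A=\varnothing\}\ge\e^{-C_0W(A)}$, and in particular $\P\{\xi_1^A\ne\varnothing\}\le C_0W(A)$.
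\end{enumerate}
\end{lemma}

\begin{proof}
The equality in part 1 is duality. The process $|\xi^{\{x\}}|$ is dominated by the linear birth-death chain with rates $b$ and $n$. That chain is alive at time $t$ with probability $(1+n\int_0^t\e^{-\theta s}\d s)^{-1}$, which proves part 1.

For part 2, additivity lets us assume that $A\subset I_0$. If $|A|\le n$, then \eqref{first} suffices. So we may take $A=I_0$ and, by \eqref{first} again, $t=\frac12$. Let $t_0<\dots<t_l=\frac12$ be the powers of $2$ in $[1/n,\frac12]$. Put $t_{-1}:=0$ and $J_{-1}:=I_0$, and let $J_k$ be the $t_k^{1/4}$-neighborhood of $J_{k-1}$. These intervals have bounded length. By part 1,
\[
\E|\xi^A_{1/2}\cap J_l|\lesssim n,\qquad \E|\xi^A_{t_{k-1}}\cap J_{k-1}|\lesssim n/t_k\quad(0\le k\le l);
\]
the case $k=0$ holds because $t_0<2/n$. For a path that ends outside $J_l$, consider the first $k$ such that it is outside $J_k$ at time $t_k$. It then moves at least $t_k^{1/4}$ during $[t_{k-1},t_k]$. By the Markov property, \eqref{first}, and \eqref{tail} with $\kappa=t_k^{-1/2}$,
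\[
\E|\xi_{1/2}^A\setminus J_l|\lesssim\sum_{k=0}^l\frac n{t_k}\exp\big(-t_k^{-1/4}\big)\lesssim n.
\]

Finally, part 1 and FKG give $\P\{\xi^{A}_{1/2}=\varnothing\}\ge\e^{-C|A|/n}$ for an absolute $C$. By the Markov property and Jensen's inequality, $\P\{\xi_1^A=\varnothing\}\ge\exp(-C\,\E|\xi_{1/2}^A|/n)$. Part 3 now follows from part 2, after enlarging $C_0$.
\end{proof}

\begin{lemma}\label{lem:TV}
The laws of $\{\xi_s^{A,J}\}_{s\le t}$ at two parameters $\theta$ and $\theta'$ differ in total variation by at most $|\theta-\theta'|\,(t\e^{\Theta t}|A|/n)^{1/2}$.
\end{lemma}

\begin{proof}
Let $b':=n+\theta'$. The two Markov chains have the same death rates, and their birth rates are in the ratio $b'/b$. Their relative entropy is therefore at most $(b'\log(b'/b)-b'+b)\int_0^t\E_{\theta'}|\xi_s^{A,J}|\,\d s$. The first factor is at most $(b-b')^2/n$, and the second is at most $t\e^{\Theta t}|A|$. Apply Pinsker's inequality.
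\end{proof}

\section{On the invariance principle}\label{sec:IP}

Define $U_n(t,x):=n\sum_{y\in\xi_t}Q(x,y)$ for $x\in\SS$, and interpolate linearly in $x$. We quote the following from Mueller and Tribe \cite[Theorem 1]{MT95}.\footnote{We have shifted their lattice by half a spacing, for the sake of symmetry. Counting a site among its own neighbors would change $\theta$ by $O(n^{-1/2})$, which is immaterial.}

\begin{theorem}[\cite{MT95}]\label{th:MT}
If $U_n(0)\to f$ in $\C$, then $U_n$ converges in law, as a $\C$-valued process, to the solution of \eqref{KPP}.
\end{theorem}

For $f\in\C_c$, let $B_f$ be the random set that contains each $x\in\SS$ independently with probability $f(x)/n$. Such sets are always taken independent of everything else.

\begin{lemma}\label{lem:sandwich}
If $f\in\C_c$ and $t\ge0$, then $|\xi_t^{B_f}|/n$ converges in law to $\int u(t,x)\,\d x$. Also,
\[
\limsup_{n\to\infty}\P\{\xi_{t+1}^{B_f}\ne\varnothing\}\le\P_f\{u(t)\ne0\}\le\liminf_{n\to\infty}\P\{\xi_t^{B_f}\ne\varnothing\}.
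\]
\end{lemma}

\begin{proof}
Each value $U_n(0,x)$ is about $\frac12n^{-1/2}$ times a sum of independent Bernoulli variables, and only $O(n^2)$ sites are involved. Chernoff's bound and the Borel--Cantelli lemma show that $U_n(0)\to f$ uniformly a.s., so Theorem \ref{th:MT} applies. We have $\int U_n(t,x)\,\d x=|\xi_t^{B_f}|/n$. By \eqref{first} and \eqref{tail}, the expected contribution of $\{|x|>r\}$ to this integral tends to $0$ as $r\to\infty$, uniformly in $n$. This proves the convergence in law, and with it the second inequality. For the first, Lemma \ref{lem:upper} gives $\P\{\xi_{t+1}^{B_f}\ne\varnothing\}\le\E\min(C_0|\xi_t^{B_f}|/n\,,1)$, and we let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:probe}
If $\rho_\theta(f)>0$ for some $f\in\C_c$, then for every $\eps>0$ there is an even $\phi\in\C_c$ with $\rho_\theta(\phi)\ge1-\eps$.
\end{lemma}

\begin{proof}
Let $\rho^*:=\sup_{\C_c}\rho_\theta$. The Markov property gives $\rho_\theta(f)=\E_f\rho_\theta(u(t))\le\rho^*\,\P_f\{u(t)\ne0\}$. Letting $t\to\infty$ shows that $\rho^*=1$. By Lemma \ref{lem:sandwich}, $\rho_\theta$ is increasing on $\C_c$, so we may pass to an even majorant.
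\end{proof}

\section{Connection probabilities}\label{sec:conn}

All lower bounds in this paper come from the next lemma. It applies to arbitrary sets, however clustered. The proof is a second-moment computation for Griffeath's path-counting process \cite{Griffeath}.

\begin{lemma}\label{lem:conn}
For every $r\ge1$ there are an integer $r'>r$ and $c>0$ such that, for all large $n$ and all $A,D\subset[-r,r]$,
\[
\P\big\{\xi_1^{A,(-r',r')}\cap D\ne\varnothing\big\}\ge c\,w(A)\,w(D).
\]
\end{lemma}

\begin{proof}
Passing to subsets, we assume that $1\le|A|,|D|\le n$. Let $Z_t(x)$ be the number of open paths from $A\times\{0\}$ to $(x,t)$. Let $Y:=\sum_{x\in D}Z_1(x)$, and let $Y'\le Y$ count only the paths that stay in $(-r',r')$.

A walk from $x\in A$ to $y\in D$ that leaves $(-r',r')$ does so during $[0,\frac12]$ or during $[\frac12,1]$. By reversibility, \eqref{tail}, and \eqref{sup}, such walks contribute $\lesssim\e^{-(r'-r)}n^{-2}$ to $p_1(x,y)$. The local limit theorem and \eqref{first} then give $\E Y'\ge c_r|A||D|/n^2$, provided that $r'$ is large. Since $\P\{Y'>0\}\ge(\E Y')^2/\E Y^2$, it remains to prove that
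\begin{equation}\label{second}
\E Y^2\lesssim|A||D|/n^2.
\end{equation}

A death at $x$ sets $Z(x)$ to $0$, and an arrow from $y$ to $x$ adds $Z(y)$ to $Z(x)$. This linear system has finite second moments. Put
\[
\mathcal L:=bQ-n,\qquad G_t:=\e^{t\mathcal L}=\e^{\theta t}p_t,\qquad \mu_t:=G_t\mathbf 1_A,
\]
and define
\[
q_t(x):=\E Z_t(x)^2,\qquad g_t(x,y):=\E[Z_t(x)Z_t(y)]\mathbf 1_{x\ne y},\qquad\gamma_t(x):=b\sum_yQ(x,y)g_t(x,y).
\]
Applying the generator, we find that
\[
\partial_tq=\mathcal Lq+2\gamma,\qquad\partial_tg(x,y)\le(\mathcal L_x+\mathcal L_y)g(x,y)+bQ(x,y)\big(q(x)+q(y)\big).
\]
The second relation is an equality off the diagonal. On the diagonal its left side is zero and its right side is nonnegative. Duhamel's formula gives $q_t=\mu_t+2\int_0^tG_{t-s}\gamma_s\,\d s$, and
\begin{equation}\label{pair}
g_t(x,y)\le\mu_t(x)\mu_t(y)+b\int_0^t\sum_zq_s(z)\big[G_{t-s}(z,x)\,QG_{t-s}(z,y)+QG_{t-s}(z,x)\,G_{t-s}(z,y)\big]\d s.
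\end{equation}
Multiply \eqref{pair} by $bQ(x,y)$ and sum over $y$. Because $|A|\le n$ and $b\le2n$, \eqref{sup} yields the pointwise bound
\[
\gamma_t\lesssim t^{-1/2}\mu_t+\int_0^t(t-s)^{-1/2}(I+Q)G_{t-s}q_s\,\d s\qquad(0<t\le1).
\]
Set $\Phi(t):=\|G_{1-t}q_t\|_\infty$. The operator $Q$ is a contraction that commutes with $G$, so
\[
\Phi(t)\lesssim\|\mu_1\|_\infty+\int_0^t\Big[s^{-1/2}\|\mu_1\|_\infty+\int_0^s(s-v)^{-1/2}\Phi(v)\,\d v\Big]\d s\lesssim\|\mu_1\|_\infty+\int_0^t\Phi(v)\,\d v.
\]
By Gronwall's lemma and \eqref{sup}, $\Phi\lesssim\|\mu_1\|_\infty\lesssim|A|/n^2$ on $[0,1]$. Now sum \eqref{pair} over $D\times D$ to obtain
\[
\E Y^2\le|D|\Phi(1)+|D|^2\|\mu_1\|_\infty^2+2b\int_0^1|D|\,\Phi(s)\,\|QG_{1-s}\mathbf 1_D\|_\infty\,\d s.
\]
By \eqref{sup} and $|D|\le n$, we have $b\|QG_{1-s}\mathbf 1_D\|_\infty\lesssim(1-s)^{-1/2}$. This proves \eqref{second}.
\end{proof}

The first consequence is that a set of small weight has a proportional chance of producing one of large weight nearby.

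\begin{lemma}\label{lem:grow}
For every $N\ge1$ there are an integer $m\ge1$ and $c>0$ such that, for all large $n$, all integers $a<a'$, and all $A\subset(a,a')$,
\[
\P\Big\{W\big(\xi_m^{A,(a-m,a'+2m)}\cap(a,a'+m)\big)<N\Big\}\le\e^{-cW(A)}.
\]
\end{lemma}

\begin{proof}
First let $A\subset I_0$ and $j\in\{0,1\}$. Take $r'$ from Lemma \ref{lem:conn} with $r=2$, and put $V:=w(\xi_1^{A,(-r',r')}\cap I_j)$. Partition $I_j$ into $n$ sets of $n$ sites each. At most $nV$ of these sets are hit, so $\E V\gtrsim w(A)$ by Lemma \ref{lem:conn}. On the other hand, $\P\{V>0\}\le C_0w(A)$. Since $\E V\le c_1\P\{V>0\}+\P\{V\ge c_1\}$, there is an absolute $c_1>0$ such that
\[
\P\{V\ge c_1\}\ge c_1w(A).
\]

Call a cell \emph{full} if its occupied set has weight at least $c_1$. Then $I_0$ is full at time $1$ with probability at least $c_1w(A)$. If $I_0,\dots,I_{k-1}$ are full at time $k$, then by FKG the cells $I_0,\dots,I_k$ are full at time $k+1$ with conditional probability at least $c_1^{2(k+1)}$. Take $m>\max(N/c_1,r')$. With probability at least $c_N\,w(A)$, we thus obtain weight at least $N$ in $(0,m)$ at time $m$, using only paths in $(-m,2m)$.

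For general $A$, choose a residue class of cells modulo $3m$ that carries weight at least $W(A)/(3m)$. The preceding trials from the cells of that class use disjoint sets of marks. They are therefore independent, and the lemma follows.
\end{proof}

The second consequence is the gluing lemma. It says that a set of large weight reaches whatever the nearby translates of $B_\phi$ are likely to reach. We write $B_\phi^j:=B_{\phi(\cdot-j)}$.

\begin{lemma}\label{lem:glue}
For every $\phi\in\C_c$ and $\eps>0$ there are integers $N,R\ge1$ such that the following holds for all large $n$. Let $A$ be finite with $W(A)\ge N$, let the interval $J$ contain the $R$-neighborhood of $A$, and let $D$ be a random set independent of the marks in the time interval $[0,1]$. Then
\[
\P\{\xi_1^{A,J}\cap D=\varnothing\}\le\eps+6\max_{j:\,A\cap I_j\ne\varnothing}\P\{B_\phi^j\cap D=\varnothing\}.
\]
\end{lemma}

\begin{proof}
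Choose $K,r\ge1$ with $\phi\le K\mathbf 1_{[-r,r]}$. Take $r'$ and $c$ from Lemma \ref{lem:conn}, and let $R:=r'+1$. Denote the maximum in the statement by $\pi$.

Call $j$ \emph{poor} if $|D\cap[j-r,j+r]|<n/K$. In that case $B_\phi^j$ misses $D$ with conditional probability at least $(1-K/n)^{n/K}\ge\frac13$. So each $j$ with $A\cap I_j\neq\varnothing$ is poor with probability at most $3\pi$. By Markov's inequality, outside an event of probability $6\pi$, the cells that are not poor carry at least half of $W(A)$.

Condition on such a $D$. Among the cells that are not poor, choose a residue class modulo $2r'$ that carries weight at least $N/(4r')$. For $j$ in this class, $A\cap I_j$ is joined to $D$ inside $(j-r',j+r')$ with probability at least $c\,w(A\cap I_j)/K$, and these events are independent. They all fail with probability at most $\exp(-cN/(4r'K))$. This is at most $\eps$ when $N$ is large.
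\end{proof}

\section{Strong localization}\label{sec:loc}

In this section $\phi\in\C_c$ is even, $\xi:=\xi^{B_\phi}$, and $L$ is an integer so large that $\phi$ is supported in $(-L,L)$.

We localize $\xi$ by means of two nested windows. Put $\zeta_0:=B_\phi$. Given $\zeta_{k-1}$, let $Y_k$ be the set of sites reached at time $k$ from $\zeta_{k-1}\times\{k-1\}$. Let $Y_k'\subset Y_k$ consist of those reached by a path that stays in $(-2L,2L)$. Define
\[
\zeta_k:=Y_k'\cap(-L,L),\qquad S_k^+:=Y_k'\cap(L,2L),\qquad S_k^-:=Y_k'\cap(-2L,-L),\qquad F_k:=Y_k\setminus Y_k'.
\]
Thus $\zeta$ is the localized process, $S_k^\pm$ is what it sheds on the two sides, and $F_k$ is the localization error. Set
\[
H_T^\pm:=\sum_{k=1}^TW(S_k^\pm),\qquad H_T:=H_T^++H_T^-.
\]
The variables $W(\zeta_T)$ and $H_T^\pm$ are increasing in the sense of the FKG inequality. They depend only on $B_\phi$ and on the marks in $(-2L,2L)\times[0,T]$.

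Since $W(\zeta_k)\le2L$, part 3 of Lemma \ref{lem:upper} bounds the lifetime of $\zeta$:
\begin{equation}\label{life}
\P\{\zeta_{T_L}\ne\varnothing\}\le\big(1-\e^{-2C_0L}\big)^{T_L}\le\e^{-1},\qquad\text{where }T_L:=\lceil\e^{2C_0L}\rceil.
\end{equation}
The error is small over this entire lifetime.

\begin{lemma}\label{lem:loc}
As $L\to\infty$, uniformly in all large $n$,
\[
\frac1n\sum_{k=1}^{T_L}\E|F_k|\to0.
\]
In addition, $\E|\xi_k\setminus\zeta_k|/n\to0$ and $\E H_k\to0$ for each fixed $k$.
\end{lemma}

\begin{proof}
By part 1 of Lemma \ref{lem:upper}, $\E|\zeta_k|\lesssim nL$ for $k\ge1$. The same holds for $k=0$ once $L$ is large. Every point of $F_k$ is the end of a path that starts in $\zeta_{k-1}$ and moves at least $L$ in one unit of time. Apply \eqref{first}, and \eqref{tail} with $\kappa=2C_0+1$, to see that
\[
\frac1n\sum_{k=1}^{T_L}\E|F_k|\lesssim T_L\,L\,\e^{-(2C_0+1)L}\lesssim L\e^{-L}.
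\]
Every point of $\xi_k\setminus\zeta_k$ is the end of a path from $B_\phi$ that leaves $(-L,L)$ by time $k$. So \eqref{first} and \eqref{tail} give the second claim. The third follows because $S_k^\pm\subset\xi_k\setminus\zeta_k$.
\end{proof}

We now find a box in which the localized process leaves a large weight both on the top and on the sides.

\begin{proposition}\label{pr:scale}
Let $0<\eps\le\frac1{25}$ and $N'\ge1$, and suppose that $\rho_\theta(\phi)\ge1-\eps$. There is an integer $s_0\ge1$ with the following property. Given $T_0\ge s_0$, if $L$ is large enough, and then $n$ is large enough, there is an integer $T\in(T_0,T_L]$ such that, for both signs,
\begin{align}
\P\big\{W\big(\zeta_s\cap\pm(0,L)\big)\le N'/2\big\}&\le\eps^{1/4}\qquad\text{for all integers }s_0\le s<T,\label{top}\\
\P\big\{H_T^\pm\le N'/2\big\}&\le2\eps^{1/4}.\label{side}
\end{align}
\end{proposition}

\begin{proof}
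\emph{Step 1: A small boundary weight allows extinction.}
Fix an integer $T\ge1$. For each $k\le T$, explore all open paths in the time interval $[k-1,k]$ that start from $\zeta_{k-1}$. Let $\mathcal O$ be the space-time set that they cover, and let $\mathscr G$ be generated by $B_\phi$, $\mathcal O$, and the marks on $\mathcal O$. All the sets $\zeta_k$, $S_k^\pm$, $F_k$ with $k\le T$ are $\mathscr G$-measurable. The exploration proceeds forward in time and inspects only marks at points already reached. Hence, given $\mathscr G$, the marks off $\mathcal O$ are still Poisson with the original rates.

Put $A_k:=Y_k\setminus\zeta_k$ for $k<T$, and $A_T:=Y_T$. Suppose that an open path runs from $B_\phi\times\{0\}$ to time $T+1$. Its last point in $\mathcal O$ lies in $A_k\times\{k\}$ for some $k\le T$. From there it continues for at least one unit of time without meeting $\mathcal O$. Fill in $\mathcal O$ with independent marks, and apply part 3 of Lemma \ref{lem:upper} in each of the disjoint time intervals $[k,k+1]$. This gives
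\begin{equation}\label{die}
\P(\xi_{T+1}=\varnothing\mid\mathscr G)\ge\prod_{k=1}^T\e^{-C_0W(A_k)}\ge\exp\Big\{-C_0\Big(W(\zeta_T)+H_T+\frac1n\sum_{k=1}^T|F_k|\Big)\Big\}.
\end{equation}

\emph{Step 2: The boundary weight is large.}
For $s_0\le T\le T_L$, \eqref{die} implies that
\[
\P\{W(\zeta_T)+H_T\le2N'\}\le\P\{\zeta_{s_0}=\varnothing\}+\P\Big\{\sum_{k\le T_L}|F_k|>n\Big\}+\e^{C_0(2N'+1)}\,\P\{\xi_{s_0}\ne\varnothing,\ \xi_{T+1}=\varnothing\}.
\]
By Lemma \ref{lem:sandwich}, the upper limit in $n$ of the last probability is at most $\P_\phi\{u(s_0-1)\ne0\}-\rho_\theta(\phi)$. Choose $s_0$ so that this bound is at most $\eps\,\e^{-C_0(2N'+1)}$. Next, by Lemma \ref{lem:upper},
\[
\P\{\zeta_{s_0}=\varnothing\}\le\P\{\xi_{s_0+1}=\varnothing\}+C_0\,\E|\xi_{s_0}\setminus\zeta_{s_0}|/n,
\]
and the first term on the right has upper limit at most $\eps$. Lemma \ref{lem:loc} controls the remaining terms. For fixed $L$ only finitely many $T$ are involved. So if $L$ is large, and then $n$ is large,
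\begin{equation}\label{total}
\P\{W(\zeta_T)+H_T\le2N'\}\le4\eps\qquad\text{for all }s_0\le T\le T_L.
\end{equation}

\emph{Step 3: The choice of $T$.}
Let $T$ be the least integer $\ge s_0$ such that $\P\{W(\zeta_T)\le N'\}>\sqrt\eps$. By \eqref{life}, $T\le T_L$. When $L$ is large, Lemma \ref{lem:loc} gives $\P\{H_{s}>N'\}\le\eps$ for all $s\le T_0$. Together with \eqref{total}, this shows that $\P\{W(\zeta_s)\le N'\}\le5\eps\le\sqrt\eps$ for $s_0\le s\le T_0$. Hence $T>T_0$.

By FKG and \eqref{total}, $\P\{W(\zeta_T)\le N'\}\,\P\{H_T\le N'\}\le4\eps$, and so $\P\{H_T\le N'\}\le4\sqrt\eps$. Reflection symmetry and FKG give $\P\{H_T^\pm\le N'/2\}^2\le\P\{H_T\le N'\}$, which proves \eqref{side}. The same argument, applied to the two halves of $\zeta_s$, deduces \eqref{top} from the minimality of $T$.
\end{proof}

\section{A finite-volume criterion}\label{sec:block}

The main technical result of the paper says that survival of $u$ forces a local condition. That condition holds for all long ranges and tolerates a decrease of $\theta$.

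\begin{theorem}\label{th:block}
Suppose that $\rho_\theta(f)>0$ for some $f\in\C_c$, and let $\eps_0>0$. There are integers $1\le N\le L$ and a number $\eta\in(0,\theta)$ with the following property. For every large $n$ there is an integer $T^*\ge1$ such that the process with parameter $\theta-\eta$ satisfies
\begin{equation}\label{block}
\P\Big\{W\big(\xi_{T^*}^{A,(-19L,19L)}\cap\pm(3L,9L)\big)\ge N\text{ for both signs}\Big\}\ge1-\eps_0
\end{equation}
for every $A\subset(-3L,3L)$ with $W(A)\ge N$.
\end{theorem}

\begin{proof}
We work at parameter $\theta$ until the last step. Let $\eps\in(0,\frac1{25}]$; it will be fixed in terms of $\eps_0$ alone. Choose, in this order:
\begin{itemize}
\item $\phi$ from Lemma \ref{lem:probe}, and then $N$ and $R$ from Lemma \ref{lem:glue};
\item $m$ and $c$ from Lemma \ref{lem:grow};
\item $N'\ge2N$ so large that $m\e^{-cN'/(2m)}\le\eps$ and $\e^{-N'/(8N)}\le\eps$;
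\item $s_0$ from Proposition \ref{pr:scale}, and $T_0:=2s_0+m+2$;
\item $L\ge\max(N,R,2m)$ large enough for Proposition \ref{pr:scale}.
\end{itemize}
For large $n$, let $T$ be given by that proposition, and put $T^*:=14T$.

\emph{Step 1: From the side of the box to a single time.}
We claim that, with probability at least $1-3\eps^{1/4}$, there is an integer $\tau\le T+m$ such that
\begin{equation}\label{tau}
W\big(\xi_\tau^{B_\phi,(-3L,3L)}\cap(L,3L)\big)\ge N.
\end{equation}
Let $\mathcal A_k$ be the event that open paths from $S_k^+\times\{k\}$ that stay in $(L-m,2L+2m)$ produce weight at least $N$ in $(L,2L+m)$ at time $k+m$. On $\mathcal A_k$, \eqref{tau} holds with $\tau=k+m$. The event $\mathcal A_k$ is determined by time $k+m$. By Lemma \ref{lem:grow}, given the history up to time $k$, it fails with probability at most $\exp(-cW(S_k^+))$. Successive conditioning shows that, for each residue $i$,
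\[
\E\prod_{k\le T,\ k\equiv i\ (\mathrm{mod}\ m)}\mathbf 1_{\mathcal A_k^c}\,\e^{cW(S_k^+)}\le1.
\]
If $H_T^+>N'/2$, then some residue class contributes at least $N'/(2m)$ to $H_T^+$. So the probability that $H_T^+>N'/2$ and no $\mathcal A_k$ occurs is at most $m\e^{-cN'/(2m)}\le\eps$. The claim follows from \eqref{side}. Its mirror image holds by symmetry.

\emph{Step 2: A sparse target.}
Define an independent random set $\mathcal T\subset(-3L,3L)$ as follows. Retain each cell with probability $1/(2N)$, and then retain each site of a retained cell with probability $1/n$, all independently. A fixed set $A\subset(-3L,3L)$ meets $\mathcal T$ in $I_j$ with probability between $w(A\cap I_j)/(4N)$ and $w(A\cap I_j)/(2N)$. Consequently,
\begin{equation}\label{sparse}
1-\frac{W(A)}{2N}\le\P\{A\cap\mathcal T=\varnothing\}\le\e^{-W(A)/(4N)}.
\end{equation}
Let $D_t$ be the set of sites $x$ such that $(x,t)$ is joined to $\mathcal T\times\{T^*\}$ by an open path in $(-13L,13L)$. It is independent of the marks before time $t$. For integers $|j|\le9L$ and $1\le t\le T^*$, define
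\[
\pi(j,t):=\P\{B_\phi^j\cap D_t=\varnothing\}.
\]

\emph{Step 3: Backward induction.}
We bound $\pi(j,t)$ in three cases. In each case we run the process from $B_\phi^j$ at time $t$. All paths used stay within distance $4L$ of $j$, hence inside $(-13L,13L)$.

(a) Suppose that $3L<|j|\le9L$ and $t+2T\le T^*$. Apply Step 1 on the side that faces the origin, and stop at the first integer time $t+\tau$ at which the corresponding form of \eqref{tau} holds. Then apply the Markov property and Lemma \ref{lem:glue} with $D=D_{t+\tau+1}$. Because $T+m+1\le2T$, we obtain
\[
\pi(j,t)\le4\eps^{1/4}+6\max\{\pi(i,t'):\ |i|\le|j|-L,\ t<t'\le t+2T\}.
\]

(b) Suppose that $|j|\le3L$ and $T^*-t\ge T$. Apply \eqref{top} with $s=\lceil T/2\rceil-1$. Use the right half of the top if $j\le0$, and the left half otherwise; that half lies in $(-3L,3L)$. Lemma \ref{lem:glue} gives
\[
\pi(j,t)\le2\eps^{1/4}+6\max\{\pi(i,t+\lceil T/2\rceil):\ |i|\le3L\}.
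\]
The time that then remains is at least $\lfloor T/2\rfloor\ge s_0$.

(c) Suppose that $|j|\le3L$ and $s_0\le T^*-t<T$. Apply \eqref{top} with $s=T^*-t$, on the same half as in (b), and then the upper bound in \eqref{sparse}. This gives
\[
\pi(j,t)\le\eps^{1/4}+\e^{-N'/(8N)}\le2\eps^{1/4}.
\]

Start from $t=1$ and any $|j|\le9L$. At most six uses of (a) lead to $|j|\le3L$, at a time no later than $13T$. At most $28$ uses of (b) then lead to case (c). Therefore $\pi(j,1)\lesssim\eps^{1/4}$, with an absolute implied constant.

\emph{Step 4: Conclusion.}
Let $A\subset\pm(3L,9L)$ have $W(A)\ge N$. By Lemma \ref{lem:glue} with $D=D_1$, the set $\xi_{T^*}^{A,(-13L,13L)}$ misses $\mathcal T$ with probability $\lesssim\eps^{1/4}$. The lower bound in \eqref{sparse} shows that a set of weight less than $N$ in $(-3L,3L)$ misses $\mathcal T$ with probability at least $\frac12$. Hence
\[
\P\Big\{W\big(\xi_{T^*}^{A,(-13L,13L)}\cap(-3L,3L)\big)<N\Big\}\lesssim\eps^{1/4}.
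\]
Translate by $\mp6L$, and fix $\eps$ small. We obtain \eqref{block} at parameter $\theta$, with $\eps_0/2$ in place of $\eps_0$.

It suffices to check \eqref{block} when $|A|=Nn$, since every set of weight at least $N$ has a subset of that size and of weight $N$. Also, $T^*\le14T_L$, which does not depend on $n$. Lemma \ref{lem:TV} therefore provides $\eta>0$, independent of $n$ and $A$, such that lowering $\theta$ by $\eta$ changes the probability in \eqref{block} by at most $\eps_0/2$.
\end{proof}

\begin{corollary}\label{co:open}
Suppose that $\rho_\theta(f)>0$ for some $f\in\C_c$. Then there is $\eta\in(0,\theta)$ such that the contact process with parameter $\theta-\eta$ survives with positive probability for all large $n$, and $\rho_{\theta-\eta}(\psi)\ge\frac12$ for some $\psi\in\C_c$.
\end{corollary}

\begin{proof}
Call $(j,k)\in\Z\times\Z_+$ \emph{good} if $\xi_{kT^*}$ has weight at least $N$ in $6jL+(-3L,3L)$. Given the history up to time $kT^*$, a good site makes both $(j\pm1,k+1)$ good on an event of probability at least $1-\eps_0$. That event depends only on the marks in $(6jL+(-19L,19L))\times[kT^*,(k+1)T^*]$. So these events are conditionally independent for sites at mutual distance at least $7$.

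The comparison theorem for finitely dependent oriented percolation \cite[Theorems 4.1 and 4.3]{Durrett} now applies. It provides an absolute $\eps_0>0$ such that, if $(0,0)$ is good, then there are good sites at every level with probability at least $\frac12$. Use Theorem \ref{th:block} with this $\eps_0$. This proves the first assertion.

Next take $\psi\in\C_c$ with $\psi\ge2$ on $[0,N]$. Then $W(B_\psi\cap(0,N))=N$ with probability tending to $1$. Thus $\liminf_n\P\{\xi_t^{B_\psi}\ne\varnothing\}\ge\frac12$ for all $t$, and Lemma \ref{lem:sandwich} gives $\rho_{\theta-\eta}(\psi)\ge\frac12$.
\end{proof}

\section{A susceptibility bound}\label{sec:sus}

Fix a site $o\in\SS$, and define the susceptibility
\[
\chi_n(\theta):=\int_0^\infty\E_\theta|\xi_t^{\{o\}}|\,\d t\in(0,\infty].
\]
We first relate survival from one site to survival from a macroscopic set.

\begin{lemma}\label{lem:one}
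If $f\in\C_c$ is at least $1$ on $[0,1]$, then $n\,\P\{\xi_{t+1}^{\{o\}}\ne\varnothing\}\le2C_0\,\P\{\xi_t^{B_f}\ne\varnothing\}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\Xi_j$ be the set reached at time $t+1$ from $(\xi_t^{\SS}\cap I_j)\times\{t\}$. By duality, translation invariance, and part 2 of Lemma \ref{lem:upper},
\[
n^2\,\P\{\xi_{t+1}^{\{o\}}\ne\varnothing\}=\E|\xi_{t+1}^{\SS}\cap I_0|\le\sum_j\E|\Xi_j\cap I_0|=\E|\Xi_0|\le C_0n\,\E\,w(\xi_t^{\SS}\cap I_0).
\]
The set $B_f$ meets any fixed $A\subset I_0$ with probability at least $w(A)/2$. So the last expectation is at most $2\P\{\xi_t^{\SS}\cap B_f\ne\varnothing\}$, which equals $2\P\{\xi_t^{B_f}\ne\varnothing\}$ by duality.
\end{proof}

The next proof is a finite-time version of Swart's argument \cite{Swart}.

\begin{proposition}\label{pr:chi}
Suppose that $\limsup_n\chi_n(\theta)=\infty$. If $0<\eta\le\Theta-\theta$ and $f\in\C_c$ is at least $1$ on $[0,1]$, then $\rho_{\theta+\eta}(f)\ge\eta/(2C_0)$.
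\end{proposition}

\begin{proof}
For $s>0$ and finite $A$, let
\[
\chi:=\int_0^s\E_\theta|\xi_t^{\{o\}}|\,\d t,\qquad h(A):=\chi^{-1}\int_0^s\E_\theta|\xi_t^A|\,\d t.
\]
Then $h(\varnothing)=0$ and $h(\{o\})=1$. By additivity, adding one point to $A$ increases $h$ by an amount $\Delta\in[0,1]$. If $\mathcal G_\theta$ is the generator of the contact process, then
\[
\mathcal G_\theta h(A)=\chi^{-1}\big(\E_\theta|\xi_s^A|-|A|\big)\ge-|A|/\chi.
\]
Define $a>0$ by $\e^a=1+\eta/b$, and let $\Psi:=1-\e^{-ah}$. Raising $\theta$ by $\eta$ multiplies all birth rates by $\e^a$. For $\Delta\in[0,1]$,
\[
\e^a\big(1-\e^{-a\Delta}\big)\ge(\e^a-1)\Delta\qquad\text{and}\qquad\e^{a\Delta}-1\le(\e^a-1)\Delta.
\]
Apply the first inequality to births and the second to deaths. This gives
\[
\mathcal G_{\theta+\eta}\Psi(A)\ge(\e^a-1)\,\e^{-ah(A)}\,\mathcal G_\theta h(A)\ge-\frac{\eta|A|}{b\chi}.
\]
Now use Dynkin's formula and \eqref{first}, and let $s\to\infty$. Since $\Psi(A)\le\mathbf 1_{A\ne\varnothing}$, we obtain
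\[
\P_{\theta+\eta}\{\xi_t^{\{o\}}\ne\varnothing\}\ge\frac\eta{b+\eta}-\frac{\eta\,t\e^{\Theta t}}{b\,\chi_n(\theta)}.
\]
Hence $\limsup_nn\,\P_{\theta+\eta}\{\xi_t^{\{o\}}\ne\varnothing\}\ge\eta$ for every $t$. Lemmas \ref{lem:one} and \ref{lem:sandwich} complete the proof.
\end{proof}

We can now prove the results of the Introduction.

\begin{proof}[Proof of Theorem \ref{th:crit}]
If $\rho_{\theta_c}(f)>0$ for some $f\in\C_c$, then Corollary \ref{co:open} gives survival at a parameter below $\theta_c$. This contradicts \eqref{MT}, so $\rho_{\theta_c}\equiv0$.

By Lemmas \ref{lem:sandwich} and \ref{lem:TV}, for each $t>0$ and $f\in\C_c$ there is $C_{t,f}$ such that
\[
\rho_\theta(f)\le\P_f^{\theta_c}\{u(t)\ne0\}+C_{t,f}\,|\theta-\theta_c|.
\]
Let $\theta\downarrow\theta_c$, and then $t\to\infty$, to see that $\rho_\theta(f)\to0$.

Finally, let $\theta=\theta_c$, and fix $\psi\in\C_c$ with $\psi\ge1$ on $[0,1]$. Every $f\in\C$ is a limit of initial densities $U_n(0)$. Indeed, this was shown for $\C_c$ in the proof of Lemma \ref{lem:sandwich}, and $\C_c$ is dense in the metrizable space $\C$. For every initial set, duality gives $\E U_n(t,x)\le n\P\{\xi_t^{\{o\}}\ne\varnothing\}$. Theorem \ref{th:MT}, Fatou's lemma, and Lemmas \ref{lem:one} and \ref{lem:sandwich} now yield
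\[
\E_f\int_x^{x+1}u(t,y)\,\d y\le2C_0\,\P_\psi\{u(t-2)\ne0\}\qquad(t\ge2,\ x\in\R).
\]
The right side does not depend on $f$, and it tends to $\rho_{\theta_c}(\psi)\cdot2C_0=0$. Integrating over $f$ shows that every stationary distribution is concentrated at $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $\theta<\theta_c$. Proposition \ref{pr:chi}, with $\eta<\theta_c-\theta$, and \eqref{MT} show that
\begin{equation}\label{chi:bdd}
\chi_n(\theta)\le K\qquad\text{for some $K<\infty$ and all large $n$}.
\end{equation}
So there is $t_n\in[1,1+2K]$ with $\E|\xi_{t_n}^{\{o\}}|\le\frac12$. By additivity, $t\mapsto\E|\xi_t^{\{o\}}|$ is submultiplicative, and it is at most $\e^{\theta t}$. Hence $\E|\xi_t^A|\le C\e^{-ct}|A|$, with $c,C>0$ independent of $n$. Lemma \ref{lem:upper} then gives $\P\{\xi_{t+1}^A\ne\varnothing\}\le C_0C\e^{-ct}|A|/n$. Take $A=B_f$, and apply Lemma \ref{lem:sandwich} and Fatou's lemma. This proves part 1.

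For part 2, let $\theta_c<\theta_0<\theta$. By \eqref{MT} and Corollary \ref{co:open}, the contact process with parameter $\theta_0$ survives with positive probability for all large $n$. So $\chi_n(\theta_0)=\infty$ for those $n$. Proposition \ref{pr:chi} gives $\rho_\theta(f)\ge(\theta-\theta_0)/(2C_0)$, and we let $\theta_0\downarrow\theta_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:range}]
If $\theta>\theta_c$, then Corollary \ref{co:open} shows that $\lambda_c(M_n)\le1+\theta/n$ for all large $n$. If $\theta<\theta_c$, then \eqref{chi:bdd} shows that the contact process dies out, so $\lambda_c(M_n)\ge1+\theta/n$ for all large $n$. Therefore $n(\lambda_c(M_n)-1)\to\theta_c$. Since $M_n^{2/3}/n\to1$, the theorem follows.
\end{proof}

\end{document}
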